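\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{convention}[equation]{Convention}

\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Noise-Induced Stabilization of Ginzburg--Landau Equations]
{Noise-Induced Stabilization of Ginzburg--Landau Equations}
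\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that additive noise can stabilize an explosive partial differential
equation, answering a question of Herzog and Mattingly. The main example is the
cubic--quintic complex Ginzburg--Landau equation on the circle, with a
destabilizing cubic term and a conservative, focusing quintic term. This
equation has solutions which blow up. Under space-time white noise of any
positive strength, the solution from every continuous initial condition is
almost surely global, and its law converges to a unique invariant measure
exponentially fast, uniformly in the initial condition. In contrast, every
Galerkin truncation of the noisy equation explodes almost surely. The theorem
extends to leading terms of any odd degree, to arbitrary lower-order terms and
to all dimensions, under the classical restriction on the linear dispersion. For
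equations of high degree without linear dispersion, we prove that forcing two
Fourier modes prevents explosion, while forcing one does not.
\end{abstract}

\maketitle

\section{Introduction}

Consider the cubic--quintic complex Ginzburg--Landau equation on the circle
$\T=\R/2\pi\Z$,
\begin{equation}\label{eq:cq}
\left\{\begin{aligned}
du&=\big[(1+i\beta)\partial_x^2u+au+(1+ib)|u|^2u+i\gamma|u|^4u\big]\,dt
      +\sigma\,dW\\
u_0&\in C(\T;\C)
\end{aligned}\right.
\end{equation}
where $a,b,\beta,\gamma\in\R$, $\beta\gamma>0$, $\sigma\geq0$ and $\partial_tW$
is complex space-time white noise. Neither nonlinear term is dissipative. When
$\sigma=0$, the modulus of a spatially constant solution obeys
$\dot\rho=a\rho+\rho^3$, so it blows up whenever $\rho(0)^2>\max(0,-a)$. We will
prove that for every $\sigma>0$ and every $u_0$ the solution is almost surely
global, and that the resulting Markov process is uniformly exponentially ergodic.

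Stabilization of this kind is well understood for many ordinary differential
equations \cite{AKM,BHW,LMS,Sch}. In particular, Herzog and Mattingly
\cite{HM1,HM2} proved that additive noise stabilizes the planar flow
$\dot z=z^{n+1}+F(z,\bar z)$ for every polynomial $F$ of lower degree. At the end
of \cite{HM2} they singled out, as the most interesting open direction, the
problem of exhibiting the same effect in an unstable PDE.

The known results for PDEs use noise of a different nature. Explosion can be
prevented by multiplicative noise whose coefficient grows fast enough to
overpower the drift; see \cite{CZ} and its references. Strong transport noise
delays explosion with high probability \cite{Agr,FGL}. Chen \cite{Chen} obtains
global solutions of the Navier--Stokes equations with high probability, using a
forcing whose random coefficients are built from the initial condition. Ordinary
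additive noise often does harm: for $\partial_tu=\partial_x^2u+u_+^p$ it makes
every nonnegative initial condition explode \cite{FBG}. We know of no earlier
example of an explosive semilinear PDE which a fixed additive noise makes almost
surely global from all initial conditions. On the deterministic side, global
existence for equations like \eqref{eq:cq} is known when the leading term is
strictly dissipative \cite{CF}. The idea that nonlinear dispersion can arrest
blow-up without such a term goes back to Hocking and Stewartson \cite{HS}, and
has been studied formally and numerically; see \cite{AK,PSKK}.

The mechanism here has no finite-dimensional counterpart within \eqref{eq:cq}:
with noise, the reaction ODE and all Galerkin truncations explode almost surely.
What stabilizes the PDE is the supply of ever smaller scales. At amplitude $M$
the cubic term needs a time $M^{-2}$ to act, whereas the quintic term and the
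Laplacian balance on the much shorter time $M^{-4}$. A solution which varies on
the corresponding length $M^{-2}$ loses mass far faster than the cubic term can
supply it. In order to grow, the solution must therefore be nearly constant on
space-time boxes that are large in these units. We call such a box a
\emph{plateau}. Since $\beta\gamma>0$, a plateau is modulationally unstable, and
we show that it survives the noise only with a stretched exponentially small
probability. Once high plateaus are excluded, a deterministic argument turns the
viscosity into a nonlinear damping of degree close to five.

That instability of an undamped set can move energy to damped modes is the
principle behind the finite-dimensional results of Bedrossian and Liss \cite{BL}
and Bedrossian, Blumenthal, Callis and Liss \cite{BBCL}. Their equations do not
explode, and the question there is the existence of a stationary measure. Here the
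transfer has to outrun a blow-up, at an unknown place and scale, with no prior
control of the solution elsewhere. For this reason our instability estimate is
local in space and time, and it replaces the construction of a Lyapunov function.

Section~\ref{sec:prelim} gives the general setting and the main results. In
Section~\ref{sec:asym} we identify the operator which governs the dynamics near a
plateau and show that plateaus are unlikely. The effective damping is derived in
Section~\ref{sec:damp} and used in Section~\ref{sec:global} to prove global
bounds. Section~\ref{sec:two} treats, by a different argument, equations without
linear dispersion that are forced on as few as two modes.
Section~\ref{sec:mix} proves convergence to equilibrium, and
Section~\ref{sec:opt} shows that several features of the results cannot be
improved. Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

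Fix integers $n,d\geq1$. Let $\X=C(\T^d;\C)$ with the supremum norm $\|\cdot\|$,
and write $\|\cdot\|_m$ for the norm of $L^m(\T^d)$. Functions on $\T^d$ are
identified with periodic functions on $\R^d$. We study
\begin{equation}\label{eq:main}
du=\big[(1+i\beta)\Delta u+f(u)\big]\,dt+\sigma\,dW,\qquad
f(z)=i\gamma|z|^{2n}z+F(z),
\end{equation}
with $u(0)=u_0\in\X$, $\beta,\gamma\in\R$ and $\sigma\in(0,1]$. The lower-order
term $F$ is a $C^1$ map of the plane satisfying
\begin{equation}\label{eq:F}
|DF(z)|\leq C(1+|z|)^{p-1}\qquad\text{for some }1\leq p<2n+1 .
\end{equation}
No sign or symmetry is assumed, and every polynomial in $(z,\bar z)$ of degree at
most $2n$ is allowed. The noise is
\begin{equation}\label{eq:W}
W(t,x)=\sum_{k\in\Z^d}q_kB_k(t)e^{ik\cdot x},\qquad q_k\geq0,\qquad
\sum_kq_k^2(1+|k|)^{\eta-2}<\infty
\end{equation}
for some $\eta>0$, where the real and imaginary parts of the $B_k$ are
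independent standard Brownian motions. The restriction $\sigma\leq1$ loses
nothing, since the $q_k$ can be rescaled.

\begin{definition}
The noise is \textsc{non-degenerate} if $\inf_kq_ke^{|k|^s}>0$ for every $s>0$.
\end{definition}

Examples are space-time white noise when $d=1$, the choice $q_k=(1+|k|)^{-s}$
with $s>\frac d2-1$, and the spatially smooth noise $q_k=\exp(-\log^2(2+|k|))$.
For non-degenerate noise the Cameron--Martin norm of a forcing term
$h=\sum_k\hat h(t,k)e^{ik\cdot x}$ is given by
$\|h\|_\HH^2=\int_0^\infty\sum_kq_k^{-2}|\hat h(t,k)|^2\,dt$.

We recall the standard local theory; see \cite{DPZ}. The semigroup
$S(t)=e^{t(1+i\beta)\Delta}$ is convolution with a complex Gaussian, so that
\begin{equation}\label{eq:S}
\|S(t)g\|\leq C_S\|g\|,\qquad\|\nabla S(t)g\|\leq C_St^{-1/2}\|g\|
\end{equation}
for some $C_S\geq1$. By \eqref{eq:W} and Kolmogorov's criterion,
$Z(t)=\sigma\int_0^tS(t-s)\,dW(s)$ is continuous in $\X$. By Fernique's theorem,
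\begin{equation}\label{eq:Z}
\PP\Big[\sup_{t\leq1}\|Z(t)\|>R\Big]\leq Ce^{-cR^2}
\end{equation}
uniformly in $\sigma\leq1$. The solution is $u=v+Z$, where
$v(t)=S(t)u_0+\int_0^tS(t-s)f(v+Z)\,ds$. This equation is solved path by path, up
to a maximal time $\tau>0$, and $u$ is unbounded on $[0,\tau)$ if $\tau<\infty$.
On compact subintervals of $[0,\tau)$, the solution depends continuously on
$(u_0,Z)$. We call \eqref{eq:main} \emph{non-explosive} if $\tau=\infty$ almost
surely for each $u_0\in\X$. In that case it defines a Feller semigroup $P_t$.

Our main result is the following.

\begin{theorem}\label{thm:A}
Suppose that $\beta\gamma>0$, that the noise is non-degenerate, and that
\begin{equation}\label{eq:DGL}
nd\leq2\qquad\text{or}\qquad|\beta|<\frac{2\sqrt{nd-1}}{nd-2}.
\end{equation}
Then \eqref{eq:main} is non-explosive for every $\sigma\in(0,1]$. Moreover there
is $\nu>0$ such that for each $t_0>0$
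\begin{equation}\label{eq:expmom}
\sup_{u_0\in\X}\ \sup_{t\geq t_0}\ \E\exp\big(\|u(t)\|^\nu\big)
\leq\frac{C(t_0)}{\sigma}.
\end{equation}
Neither $\nu$ nor $C(t_0)$ depends on $\sigma$.
\end{theorem}

Equation \eqref{eq:cq} is the case $n=2$, $d=1$, so the theorem covers it for all
$\beta\gamma>0$. Condition \eqref{eq:DGL} is the one under which Doering, Gibbon
and Levermore \cite{DGL} obtain global regularity for the dissipative equation
from $L^m$ estimates.

The second result concerns the reaction--diffusion system obtained when
$\beta=0$. It requires a leading term of high degree, but allows very degenerate
noise.

\begin{theorem}\label{thm:B}
Suppose that $\beta=0$, $\gamma\neq0$ and that $F$ is a polynomial in
$(z,\bar z)$ of degree at most $p$. Suppose that $q_k$ decays faster than every
power of $|k|$ and is non-zero for at least two values of $k$. If
\begin{equation}\label{eq:omega}
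\omega:=\frac{n-12}{3(d+3)}-\frac{p(d+4)}2>0,
\end{equation}
then \eqref{eq:main} is non-explosive for every $\sigma\in(0,1]$, and
\[
\sup_{u_0\in\X}\ \sup_{t\geq t_0}\ \E\|u(t)\|^{\omega'}<\infty
\qquad\text{for all }t_0>0\text{ and }0<\omega'<\omega .
\]
\end{theorem}

To describe the long-time behavior, let $\Psi(u)=\exp(\|u\|^\nu)$ in the setting
of Theorem~\ref{thm:A} and $\Psi(u)=1+\|u\|^{\omega'}$ in that of
Theorem~\ref{thm:B}. As in \cite{HM2}, we use the weighted total variation
distance $d_\Psi(\mu_1,\mu_2)=\sup_{|\phi|\leq\Psi}\int\phi\,d(\mu_1-\mu_2)$.

\begin{theorem}\label{thm:C}
Under the hypotheses of Theorem~\ref{thm:A} or Theorem~\ref{thm:B}, $P_t$ has an
invariant probability measure $\mu$, and $\int\Psi\,d\mu<\infty$. If the noise is
non-degenerate, then $\mu$ is unique, and there are $C,c>0$ such that
\[
d_\Psi(\mu_1P_t,\mu_2P_t)\leq Ce^{-ct}\|\mu_1-\mu_2\|_{TV}
\]
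for all $t\geq1$ and all probability measures $\mu_1,\mu_2$ on $\X$.
\end{theorem}

\begin{remark}
By \eqref{eq:expmom} and Jensen's inequality,
$\int\|u\|^\nu d\mu\leq\log(C/\sigma)$ in the setting of Theorem~\ref{thm:A}. A
noise of size $\sigma$ thus confines the solution to amplitudes bounded by a power
of $\log(1/\sigma)$.
\end{remark}

\begin{remark}
We do not assert that a typical solution of the deterministic equation explodes.
In the planar systems of \cite{HM1,HM2}, too, the explosive trajectories are
exceptional. The point is that the noisy dynamics comes down from every initial
condition, including the explosive ones, at a uniform rate.
\end{remark}

\section{The asymptotic operator and its instability}\label{sec:asym}

In Sections~\ref{sec:asym}--\ref{sec:global} we assume the hypotheses of
Theorem~\ref{thm:A}. After complex conjugation we may take $\beta,\gamma>0$. By
\eqref{eq:DGL} we can fix
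\begin{equation}\label{eq:m}
m>\max(2,nd)\qquad\text{with}\qquad\beta^2(m-2)^2<4(m-1).
\end{equation}
We then set
\begin{equation}\label{eq:param}
\begin{gathered}
\delta=\min\{\tfrac12,\ 2n+1-p,\ m-nd\},\qquad r=2n-\delta,\\
N=20(2d+5),\qquad\kappa=\frac{\delta}{2(N+4d+8)}.
\end{gathered}
\end{equation}

\begin{convention}
In these three sections, the constants $c,C>0$ and all thresholds implied by the
word ``large'' depend only on $n,d,\beta,\gamma,F,(q_k)$ and the parameters above.
They do not depend on $u_0$ or $\sigma$.
\end{convention}

\subsection{Scaling at infinity}
Given $M>0$, a phase $\phi$ and a point $(t_0,x_0)$, define
\begin{equation}\label{eq:U}
U(s,y)=M^{-1}e^{-i(\phi+\gamma s)}\,u\big(t_0+M^{-2n}s,\ x_0+M^{-n}y\big).
\end{equation}
As $M\to\infty$, both $F$ and the noise formally disappear from the equation for
$U$, leaving $\partial_sU=(1+i\beta)\Delta U+i\gamma(|U|^{2n}-1)U$. The
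linearization at $U=1$ is the real-linear operator
\[
\LL w=(1+i\beta)\Delta w+2n\gamma i\re w .
\]
Let $\theta_*\in(0,1)$ solve $\beta(1-\theta_*^2)=2\theta_*$, and put
\[
\lambda=n\gamma\theta_*,\qquad\zeta=\theta_*+i,\qquad
\xi_*=\sqrt{\lambda/(1+\beta\theta_*)} .
\]
Since $(1+i\beta)\zeta=(1+\beta\theta_*)(i-\theta_*)$, we have
\begin{equation}\label{eq:eig}
\LL\big(\zeta\cos(\xi_*y^1)\big)=\lambda\,\zeta\cos(\xi_*y^1),
\end{equation}
where $y^1$ is the first coordinate of $y$.

The next lemma says that a push in this direction cannot be compensated from
outside a large ball. No boundary condition is imposed. The proof rests on the
fact that $\lambda$ is the maximal growth rate of $\LL$. We write $B_R$ for the
closed ball of radius $R$ about the origin.

\begin{lemma}\label{lem:growth}
Let $T$ be large, $|\xi-\xi_*|\leq T^{-2}$ and $\alpha\in\R$. Suppose that $w$,
$\partial_sw$ and $\nabla^2w$ are square integrable on $[0,T]\times B_{T^3}$, and
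that on this set
\[
\partial_sw=\LL w+g+\alpha1_{[0,1]}(s)\,\zeta\cos(\xi y^1),\qquad w(0)=0,
\qquad|w|\leq1,\qquad|g|\leq T^{-2}|w| .
\]
Then $|\alpha|\leq Ce^{-\lambda T}$.
\end{lemma}

\begin{proof}
Let
\[
P(s,y)=\alpha\,\zeta\cos(\xi y^1)\int_0^{s\wedge1}e^{\lambda(s-s')}ds',
\qquad z=w-P .
\]
By \eqref{eq:eig}, $|\LL P-\lambda P|\leq CT^{-2}|P|$. Hence $z(0)=0$ and
\[
\partial_sz=\LL z+\tilde g,\qquad|\tilde g|\leq CT^{-2}(|z|+|P|),\qquad
|z|+|P|\leq1+C|\alpha|e^{\lambda s}.
\]
Put $\theta=\theta_*+1/T<1$, and equip $\C=\R^2$ with the inner product
$\langle h,h'\rangle=h_1h_1'+\theta^2h_2h_2'$. Its norm $|\cdot|_\theta$ is
equivalent to $|\cdot|$, uniformly in $T$. Since
$|h_1h_2|\leq|h|_\theta^2/(2\theta)$,
\begin{align*}
\langle h,(1+i\beta)h\rangle&=|h|_\theta^2-\beta(1-\theta^2)h_1h_2
\geq\Big(1-\frac\beta2\big(\theta^{-1}-\theta\big)\Big)|h|_\theta^2
\geq\frac\beta T|h|_\theta^2,\\
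\langle h,2n\gamma i\re h\rangle&=2n\gamma\theta^2h_1h_2
\leq\Big(\lambda+\frac{n\gamma}T\Big)|h|_\theta^2 .
\end{align*}
The weight $\varphi(y)=(e^{-|y|/T}-e^{-T^2})_+$ vanishes outside $B_{T^3}$, and
$|\nabla\varphi|\leq T^{-1}(\varphi+e^{-T^2})$. Let
$\mathcal N(s)=\int\varphi^2|z|_\theta^2\,dy$. We integrate by parts, absorb the
term containing $\nabla\varphi$ by the first inequality above, and use
$T^{-2}|z||P|\leq T^{-1}|z|^2+T^{-3}|P|^2$. This gives
\begin{align*}
\mathcal N'&\leq\Big(2\lambda+\frac CT\Big)\mathcal N
 +CT\int|\nabla\varphi|^2|z|^2+CT^{-3}\int\varphi^2|P|^2\\
&\leq\Big(2\lambda+\frac CT\Big)\mathcal N
 +CT^{d-3}\alpha^2e^{2\lambda s}+CT^{3d}e^{-2T^2},
\end{align*}
where we used $\int\varphi^2\leq CT^d$. By Gronwall's inequality,
$\mathcal N(T)\leq CT^{d-2}\alpha^2e^{2\lambda T}+C$. On the other hand
$\int\varphi^2\cos^2(\xi y^1)\geq cT^d$, and $|P|\leq1+|z|$. Therefore
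\[
cT^d\alpha^2e^{2\lambda T}\leq\int\varphi^2|P(T)|^2
\leq CT^d+CT^{d-2}\alpha^2e^{2\lambda T}.
\]
For large $T$ the last term is absorbed on the left.
\end{proof}

\subsection{Plateaus}
For an integer $M\geq1$, let $\mathcal G_M$ be the set of triples
$(\phi,t_0,x_0)$ with
\[
\phi\in M^{-1}\Z\cap[0,2\pi],\qquad t_0\in M^{-2n}\Z\cap[0,1],\qquad
x_0\in M^{-n}\Z^d\cap[0,2\pi]^d .
\]

\begin{definition}\label{def:plateau}
Let $T=M^\kappa$. The solution has a \textsc{plateau of height} $M$ at
$(\phi,t_0,x_0)\in\mathcal G_M$ if $t_0+M^{-2n}T<\tau$ and the function
\eqref{eq:U} satisfies $|U-1|\leq T^{-3}$ on $[0,T]\times B_{T^3}$.
\end{definition}

Let $\Omega_K$ be the event that $\sup_{t\leq1}\|Z(t)\|\leq K^{1/2}$ and that
there is no plateau of any height $M\geq K$.

\begin{proposition}\label{prop:rare}
For all large $K$ and all $u_0\in\X$, we have
$\PP[\Omega_K^c]\leq C\sigma^{-1}\exp(-cK^\kappa)$.
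\end{proposition}

\begin{proof}
Fix a large $M$ and $(\phi,t_0,x_0)\in\mathcal G_M$. Let
$k=\lfloor\xi_*M^n\rfloor$ and $\xi=kM^{-n}$, so that $|\xi-\xi_*|\leq T^{-2}$.
With $s=M^{2n}(t-t_0)$, define the deterministic forcing
\[
h(t,x)=M^{2n+1}e^{i(\phi+\gamma s)}1_{[0,1]}(s)\,\zeta\cos\big(k(x^1-x_0^1)\big).
\]
It involves only the modes $(\pm k,0,\dots,0)$. Non-degeneracy, used with the
exponent $\kappa/(2n)$, gives
\[
\|h\|_\HH\leq CM^{n+1}\exp(CM^{\kappa/2})\leq Ce^{\lambda T/2}.
\]
Splitting off the Gaussian coordinate of $W$ along $h$, we write
$W=W^\perp+X\int_0^\cdot h\,dt$. Here $X$ is a centered real Gaussian variable of
variance $\|h\|_\HH^{-2}$, independent of $W^\perp$. Its density is at most
$\|h\|_\HH$.

Fix $W^\perp$, and suppose that two values $X_1,X_2$ both produce a plateau at
$(\phi,t_0,x_0)$. The corresponding solutions $u_1,u_2$ agree up to time $t_0$.
Up to time $t_0+M^{-2n}T$ their difference solves
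\[
\big(\partial_t-(1+i\beta)\Delta\big)(u_1-u_2)=f(u_1)-f(u_2)+\sigma(X_1-X_2)h .
\]
The right side is bounded, so $w=U_1-U_2$ has the regularity required in
Lemma~\ref{lem:growth}. On $[0,T]\times B_{T^3}$ both $U_1$ and $U_2$ are within
$T^{-3}$ of $1$. Hence $w$ solves the equation of that lemma with
$\alpha=\sigma(X_1-X_2)$ and, by \eqref{eq:F},
\[
|g|\leq C(T^{-3}+M^{-\delta})|w|\leq T^{-2}|w| .
\]
It follows that $|X_1-X_2|\leq C\sigma^{-1}e^{-\lambda T}$.

Given $W^\perp$, the values of $X$ which produce this plateau therefore lie in an
interval of that length, and its probability is at most
$C\sigma^{-1}e^{-\lambda M^\kappa/2}$. Since
$|\mathcal G_M|\leq CM^{1+2n+nd}$, summing over $M\geq K$ and using
\eqref{eq:Z} completes the proof.
\end{proof}

\section{Effective damping in the absence of plateaus}\label{sec:damp}

This section is deterministic. We fix a large $K$ and a sample in $\Omega_K$, and
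consider only times in $[0,1]\cap[0,\tau)$. Since $|Z|\leq K^{1/2}$ and
$r+1\geq\max(p,2n+\frac12)$, the function $v=u-Z$ satisfies
\begin{equation}\label{eq:v}
\partial_tv=(1+i\beta)\Delta v+i\gamma|v|^{2n}v+G,\qquad
|G|\leq C(K\vee|v|)^{r+1}.
\end{equation}
We want a lower bound for the dissipation
\[
D(s,t)=\int_s^t\!\!\int_{\T^d}|v|^{m-2}|\nabla v|^2 .
\]
Write $Q_\rho(t,x)=[t-\rho^2,t]\times(x+B_\rho)$ and $\rho(M)=M^{-n+4\kappa}$.

\subsection{Dissipation near a peak}

\begin{definition}
A point $(t_1,x_1)$ is a \textsc{peak of height} $M_1=|v(t_1,x_1)|$ if
$M_1\geq K$, $t_1\geq\rho(M_1)^2$ and $|v|\leq2M_1$ on $Q_{\rho(M_1)}(t_1,x_1)$.
\end{definition}

\begin{lemma}\label{lem:peak}
At every peak,
\[
\|v(t_1)\|_m^m\geq cM_1^{m-nd}\qquad\text{and}\qquad
\iint_{Q_{\rho(M_1)}(t_1,x_1)}|v|^{m-2}|\nabla v|^2\geq M_1^{m-nd-N\kappa}.
\]
\end{lemma}

\begin{proof}
Let $T=M_1^\kappa$ and $V(s,y)=M_1^{-1}v(t_1+M_1^{-2n}s,\,x_1+M_1^{-n}y)$. Put
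$Q^j=[j-T^8,0]\times B_{T^4-j}$. On $Q^0$ we have $|V|\leq2$ and, because
$10\kappa\leq\delta$,
\begin{equation}\label{eq:V}
\partial_sV=(1+i\beta)\Delta V+i\gamma|V|^{2n}V+O(T^{-10}).
\end{equation}
In particular $V$ and $\partial_sV-(1+i\beta)\Delta V$ are bounded on $Q^0$. The
usual interior estimate, obtained from a cut-off and Duhamel's formula with the
Gaussian kernel, shows that on $Q^1$ the functions $V$ and $\nabla V$ are bounded
and $\frac12$-H\"older for the parabolic distance, with uniform constants. As
$|V(0,0)|=1$, we get $|V(0,y)|\geq\frac12$ for $|y|\leq c$. Scaling back gives the
first claim.

Suppose the second claim fails, that is,
$\iint_{Q^0}|V|^{m-2}|\nabla V|^2<T^{-N}$. We will produce a plateau. The function
$|V|^m|\nabla V|^2$ is bounded and $\frac12$-H\"older on $Q^1$, and its integral
is at most $4T^{-N}$. If it takes the value $\epsilon$ at a point of $Q^2$, then it
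is at least $\epsilon/2$ on a backward cylinder of radius $c\epsilon^2$. Hence
$\epsilon^{2d+5}\leq CT^{-N}$, or $\epsilon\leq CT^{-20}$. Thus
\[
|\nabla V|\leq CT^{-10}\qquad\text{on }Q^2\cap\{|V|\geq\tfrac14\}.
\]
Let $s\in[-3T,0]$ be such that $|V(s,0)|\geq\frac12$. Integrating along rays from
the origin, we find that $|V(s,\cdot)|\geq\frac14$ on $B_{T^4-2}$, and that there
\begin{equation}\label{eq:flat}
|V(s,y)-V(s,0)|\leq CT^{-10}|y| .
\end{equation}

Let $\psi$ be smooth, supported in $B_1$ and of integral one, and set
$A(s)=\int\psi\,V(s,\cdot)$. At the times just considered, \eqref{eq:V} and
\eqref{eq:flat} give
\[
A(s)=V(s,0)+O(T^{-10}),\qquad A'=i\gamma|A|^{2n}A+O(T^{-10}).
\]
In particular $|A|'=O(T^{-10})$. By a continuity argument going backward from
$s=0$, we have $|V(s,0)|\geq\frac12$ and $|A|=1+O(T^{-9})$ on all of $[-3T,0]$.
Then $(e^{-i\gamma s}A)'=O(T^{-9})$, and so
\[
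V(s,y)=e^{i\gamma s}V(0,0)+O(T^{-6})\qquad\text{on }[-3T,0]\times B_{T^4-2}.
\]
Since $|Z|\leq M_1^{1/2}\leq M_1T^{-10}$, on the corresponding set of $(t,x)$
\begin{equation}\label{eq:uflat}
u(t,x)=v(t_1,x_1)\,e^{i\gamma M_1^{2n}(t-t_1)}+O(M_1T^{-6}).
\end{equation}

It remains to move to the grid. Take $M=\lceil M_1\rceil$, and let $t_0$ be the
largest element of $M^{-2n}\Z$ with $t_0+M^{-2n+\kappa}\leq t_1$. Choose $x_0$
within $\sqrt d\,M^{-n}$ of $x_1\in[0,2\pi)^d$, and $\phi$ within $M^{-1}$ of the
argument of $v(t_1,x_1)e^{i\gamma M_1^{2n}(t_0-t_1)}$, so that
$(\phi,t_0,x_0)\in\mathcal G_M$. The box of Definition~\ref{def:plateau} lies in
the set where \eqref{eq:uflat} holds. On it, the changes of amplitude, phase and
frequency cause a relative error $O(T/M)$. Hence
$|U-1|\leq CT^{-6}\leq M^{-3\kappa}$. This is a plateau of height $M\geq K$, which
is impossible on $\Omega_K$.
\end{proof}

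\subsection{From peaks to all large values}
We use a doubling argument of the type introduced by Pol\'a\v cik, Quittner and
Souplet \cite{PQS}. Take $K$ so large that $4\rho(M)<\pi$ and
$16\rho(M)^2\leq M^{-r}$ for all $M\geq K$.

\begin{lemma}\label{lem:double}
If $|v(t,x)|\geq M\geq K$ and $t\geq M^{-r}$, then there is a peak $(t_1,x_1)$ of
height $M_1\geq M$ with $Q_{\rho(M_1)}(t_1,x_1)\subset Q_{4\rho(M)}(t,x)$.
\end{lemma}

\begin{proof}
Let $z_0=(t,x)$. If $z_j$ is not a peak, choose
$z_{j+1}\in Q_{\rho(|v(z_j)|)}(z_j)$ with $|v(z_{j+1})|>2|v(z_j)|$. We have
$\rho(|v(z_j)|)\leq2^{-j/2}\rho(M)$ and $\sum_j2^{-j/2}<4$, so all these cylinders
lie in $Q_{4\rho(M)}(t,x)$. The procedure stops because $v$ is bounded there.
\end{proof}

\begin{proposition}\label{prop:damp}
If $M\geq K$, $s\geq0$ and $s+M^{-r}\leq t$, then
\[
\int_{s+M^{-r}}^t\int_{\T^d}(M\vee|v|)^{m+r}\leq CM^{m+r}+CM^{-\delta/2}D(s,t).
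\]
\end{proposition}

\begin{proof}
For $L\geq M$, let $E_L$ be the subset of $[s+M^{-r},t]\times\T^d$ on which
$|v|\geq L$. Note that $m-nd-N\kappa\geq0$. By Lemmas~\ref{lem:peak} and
\ref{lem:double}, each $z\in E_L$ satisfies
\[
\iint_{Q_{4\rho(L)}(z)}|v|^{m-2}|\nabla v|^2\geq L^{m-nd-N\kappa}.
\]
These cylinders lie in $[s,t]\times\T^d$. Integrating over $z\in E_L$ and using
Fubini's theorem and \eqref{eq:param}, we obtain
\[
|E_L|\leq C\rho(L)^{d+2}L^{-m+nd+N\kappa}D(s,t)=CL^{-m-r-\delta/2}D(s,t).
\]
Now multiply by $(2L)^{m+r}$ and sum over $L=2^jM$, $j\geq0$.
\end{proof}

\section{The global bounds}\label{sec:global}

\begin{proposition}\label{prop:down}
Let $\ell=(m+r)/(m-nd)$. For all large $K$ and all $u_0\in\X$, on $\Omega_K$
\[
\|u(t)\|\leq CK^\ell\qquad\text{for }t\in[5K^{-r},1]\cap[0,\tau).
\]
\end{proposition}

\begin{proof}
Test \eqref{eq:v} with $|v|^{m-2}\bar v$ and take real parts. The term
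$i\gamma|v|^{2n}v$ drops out. Where $v\neq0$, write $\bar v\nabla v/|v|=X+iY$
with $X,Y\in\R^d$. Then
\[
\re\big[(1+i\beta)\nabla v\cdot\nabla(|v|^{m-2}\bar v)\big]
=|v|^{m-2}\big[(m-1)|X|^2+|Y|^2-\beta(m-2)X\cdot Y\big],
\]
which is at least $c|v|^{m-2}|\nabla v|^2$ by \eqref{eq:m}. Hence
\begin{equation}\label{eq:energy}
\|v(t)\|_m^m+cD(s',t)\leq\|v(s')\|_m^m+C\int_{s'}^t\!\int(K\vee|v|)^{m+r},
\qquad0\leq s'\leq t .
\end{equation}

Fix $t\in[4K^{-r},1]\cap[0,\tau)$ and put $H(s)=\|v(t)\|_m^m+D(s,t)$. This is a
non-increasing function on $[0,t]$, and $H(0)<\infty$ by \eqref{eq:energy}. Let
$M\geq K$ and $s+2M^{-r}\leq t$. We average \eqref{eq:energy} over
$s'\in[s+M^{-r},s+2M^{-r}]$, and use $M^r|v|^m\leq(M\vee|v|)^{m+r}$ together with
Proposition~\ref{prop:damp}. The result is
\[
H(s+2M^{-r})\leq C_1M^{m+r}+C_1M^{-\delta/2}H(s).
\]
If $K$ is so large that $C_1K^{-\delta/2}\leq2^{-m-r-1}$, this gives
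\[
H(s)\leq2C_1(2M)^{m+r}\quad\Longrightarrow\quad H(s+2M^{-r})\leq2C_1M^{m+r}.
\]
The left inequality holds at $s=0$ for $M=2^JK$ with $J$ large enough. Apply the
implication for $M=2^JK,\dots,2K,K$ in turn. Whatever the value of $J$, the total
time used is at most $2\sum_{j\geq0}(2^jK)^{-r}\leq4K^{-r}$. We conclude that
\begin{equation}\label{eq:Lm}
\|v(t)\|_m^m\leq2C_1K^{m+r}\qquad\text{for }t\in[4K^{-r},1]\cap[0,\tau).
\end{equation}

Finally let $t\geq5K^{-r}$ and suppose $M=|v(t,x)|\geq K$. Lemma~\ref{lem:double}
gives a peak of height at least $M$ at a time in $[4K^{-r},t]$. By
Lemma~\ref{lem:peak} and \eqref{eq:Lm}, $M^{m-nd}\leq CK^{m+r}$. Since $\ell>1$
and $|Z|\leq K^{1/2}$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
On $\Omega_K$, Proposition~\ref{prop:down} excludes $\tau\in(5K^{-r},1]$. Thus
\[
\PP[\tau\leq1]\leq\PP[\Omega_K^c]+\PP[\tau\leq5K^{-r}],
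\]
and both terms vanish as $K\to\infty$. Since $u_0$ is arbitrary, restarting at
integer times shows that $\tau=\infty$ almost surely. By
Propositions~\ref{prop:rare} and \ref{prop:down}, for all large $K$
\begin{equation}\label{eq:tailA}
\sup_{u_0}\PP\Big[\sup_{5K^{-r}\leq t\leq1}\|u(t)\|>CK^\ell\Big]
\leq C\sigma^{-1}e^{-cK^\kappa}.
\end{equation}
We may assume $t_0\leq1$. Then \eqref{eq:tailA} gives \eqref{eq:expmom} for
$t\in[t_0,1]$, with any $\nu<\kappa/\ell$. For $t>1$, use the Markov property at
time $t-1$.
\end{proof}

\section{Stabilization by two Fourier modes}\label{sec:two}

We now assume the hypotheses of Theorem~\ref{thm:B}. By \eqref{eq:omega},
$n>12+2p$. Constants may depend on $\sigma$ from here on, but not on $u_0$ or $M$.

When $\beta=0$, constant states are no longer exponentially unstable, and we argue
differently. In the balance law for the momentum $\im(\bar u\nabla u)$, the quantity
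$|u|^{2n+2}$ plays the role of a pressure. At large amplitude the pressure must be
nearly constant in space, on average over time. A semimartingale with small time
averages and moderate drift has small quadratic variation, as in Norris's lemma
\cite{Nor}. With two forced modes, the quadratic variation of the non-constant part
of the pressure controls the whole solution.

\begin{proposition}\label{prop:half}
If $M$ is large and $\|u_0\|\leq M$, then with probability at least
$1-CM^{-p-\omega}$
\[
\tau>M^{-p},\qquad\sup_{t\leq M^{-p}}\|u(t)\|\leq2M,\qquad\|u(M^{-p})\|\leq M/2 .
\]
\end{proposition}

For the proof, put $T=M^{-p}$ and $\varepsilon=\sigma/M$. Fix
$\chi\in C_c^\infty(\C)$ equal to one on $\{|z|\leq2\}$, and let
$\tilde F(z)=M^{-1}\chi(z)F(Mz)$. Then $|\tilde F|+|D\tilde F|\leq CM^{p-1}$. In
this section $U$ denotes the solution of
\begin{equation}\label{eq:trunc}
dU=\big[\Delta U+i\gamma M^{2n}|U|^{2n}U+\tilde F(U)\big]dt+\varepsilon\,dW,
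\qquad U(0)=u_0/M .
\end{equation}
We have $u=MU$ as long as $\|U\|\leq2$. Because $W$ is smooth in $x$, for $t>0$
the function $U-\varepsilon W$ is smooth in $x$, with spatial derivatives that are
$C^1$ in $t$. It\^o's formula may therefore be applied pointwise.

\subsection{A priori estimates}
For each integer $j\geq1$,
\begin{equation}\label{eq:ito}
d|U|^{2j}=\big[\Delta|U|^{2j}-\mathcal D_j+\mathcal R_j\big]dt
+2j\varepsilon|U|^{2j-2}\re(\bar U\,dW),
\end{equation}
where $\mathcal D_j$ lies between two positive multiples of
$|U|^{2j-2}|\nabla U|^2$, and $|\mathcal R_j|\leq C(M^{p-1}+|U|^{2j-2})$. The
large coefficient $M^{2n}$ does not appear. As in the work of Kuksin and Nersesyan
\cite{KN}, this yields a bound in the supremum norm. Let
\[
\Gamma(t)=2\varepsilon\int_0^te^{(t-s)\Delta}\re(\bar U\,dW),\qquad
\Gamma^*=\sup_{t\leq T}\|\Gamma(t)\|,\qquad U^*=\sup_{t\leq T}\|U(t)\| .
\]
The case $j=1$ of \eqref{eq:ito} and the positivity of the heat kernel give
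\begin{equation}\label{eq:max}
\|U(t)\|^2\leq\big\|e^{(t-s)\Delta}|U(s)|^2\big\|+CM^{-1}+2\Gamma^*,
\qquad0\leq s\leq t\leq T .
\end{equation}
The maximal inequality for stochastic convolutions, proved by the factorization
method \cite{DPZ}, gives $\E(\Gamma^*)^j\leq C_jM^{-j}\E(U^*)^j$ for all large
$j$. We first apply these two bounds up to the time at which $\|U\|$ reaches a
level $R$. They give $\E(U^*)^{2j}\leq C_j+C_j\E(U^*)^j$, and hence a bound
independent of $R$. Letting $R\to\infty$, we see that $U$ exists on $[0,T]$ and that
\begin{equation}\label{eq:mom}
\E(U^*)^j\leq C_j,\qquad\E(\Gamma^*)^j\leq C_jM^{-j}\qquad\text{for all }j\geq1.
\end{equation}

Next, integrate \eqref{eq:ito} for $j=1$ and $j=2n+1$. Since $M^{p-1}T\leq1$,
\begin{equation}\label{eq:H1}
\E\int_0^T\!\!\int(1+|U|^{4n})|\nabla U|^2\leq C .
\end{equation}
In particular $\E\|\nabla U(s_0)\|_2^2\leq CM^p$ at some deterministic
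$s_0\in(0,T/4)$. The drift of $\|\nabla U\|_2^2$ is at most
$-2\|\Delta U\|_2^2+CM^{2n}\int(1+|U|^{2n})|\nabla U|^2+C$. Integrating from $s_0$
and using \eqref{eq:H1}, we find
\begin{equation}\label{eq:H2}
\sup_{T/4\leq t\leq T}\E\|\nabla U(t)\|_2^2+\E\int_{T/4}^T\|\Delta U\|_2^2\,dt
\leq CM^{2n}.
\end{equation}

\subsection{Time averages of the pressure}
Let $l\in\Z^d\setminus\{0\}$, let $\phi$ be $\cos(l\cdot x)$ or $\sin(l\cdot x)$,
and set $X(t)=\int\phi\,|U(t)|^{2n+2}$.

\begin{lemma}\label{lem:pressure}
For $T/4\leq s\leq t\leq T$ we have
$\E\big|\int_s^tX(t')\,dt'\big|\leq CM^{-n}$, uniformly in $l$.
\end{lemma}

\begin{proof}
The vector field $\psi=-|l|^{-2}\nabla\phi$ satisfies $|\psi|\leq1$ and
$\operatorname{div}\psi=\phi$. Let $J(U)=\int\psi\cdot\im(\bar U\nabla U)$. An
integration by parts shows that
\[
DJ(U)h=\im\int\bar h\,(2\psi\cdot\nabla U+\phi U).
\]
For $h=i|U|^{2n}U$ this equals
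\[
-\int|U|^{2n}\big(\psi\cdot\nabla|U|^2+\phi|U|^2\big)=-\frac n{n+1}X .
\]
Apply It\^o's formula to $J(U)$ on $[s,t]$. By \eqref{eq:mom}--\eqref{eq:H2} and
the Cauchy--Schwarz inequality, the two endpoint values and the contributions of
$\Delta U$ and $\tilde F(U)$ have $L^1(\PP)$ norm at most $CM^n$. The martingale and
the It\^o correction have $L^1(\PP)$ norm at most $C$. The only remaining term is
$-\frac{n\gamma}{n+1}M^{2n}\int_s^tX$.
\end{proof}

\subsection{Quadratic variation of the pressure}
Let $Y=|U|^{2n}U$ and $I=[3T/8,5T/8]$.

\begin{lemma}\label{lem:Y}
We have $\E\int_I\|Y\|_2^2\,dt\leq CM^{-(n-12)/(3(d+3))}$.
\end{lemma}

\begin{proof}
By \eqref{eq:ito} with $j=n+1$, we have $dX=b\,dt+d\mathcal M$, where $\mathcal M$
is a martingale whose quadratic variation has density
\[
\Sigma=(2n+2)^2\varepsilon^2\sum_kq_k^2\Big|\int\phi\,\bar Ye^{ik\cdot x}\Big|^2 .
\]
Moving one derivative from the Laplacian onto $\phi$, and using \eqref{eq:mom} and
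\eqref{eq:H1}, we get $\E\int_0^T|b|\leq C|l|$. Also
$\E\sup_{t\leq T}\Sigma^2\leq C$.

Since $n>2p$, for large $M$ we can divide $[T/4,3T/4]$ into at least four equal
intervals of length $h\in[\frac12M^{-n/2},M^{-n/2}]$. Let $\Lambda_j$ be the
piecewise linear hat functions of height one at the interior nodes. There are at
most $1/h$ of them, $\sum_j\Lambda_j\leq1$, and $\sum_j\Lambda_j^2\geq\frac12$ on
$I$. Define
\[
N_j=\int\Lambda_j\,d\mathcal M=-\int\Lambda_j'X\,dt-\int\Lambda_jb\,dt .
\]
The second expression and Lemma~\ref{lem:pressure} give
$\sum_j\E|N_j|\leq Ch^{-2}M^{-n}+C|l|\leq C|l|$. The first expression and the
Burkholder--Davis--Gundy inequality give $\sum_j\E N_j^4\leq Ch$. By It\^o's
isometry and H\"older's inequality,
\[
\E\int_I\Sigma\,dt\leq2\sum_j\E N_j^2
\leq2\Big(\sum_j\E|N_j|\Big)^{2/3}\Big(\sum_j\E N_j^4\Big)^{1/3}
\leq C|l|M^{-n/6}.
\]

Fix two modes $k_1\neq k_2$ with $q_{k_1},q_{k_2}>0$. Combining the two choices of
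$\phi$, the last estimate bounds the Fourier coefficients $\hat Y(k_1+l)$ and
$\hat Y(k_2+l)$ for every $l\neq0$. Every $k\in\Z^d$ is of one of these two forms.
This is where the second mode is needed. Thus
\[
\E\int_I|\hat Y(k)|^2dt\leq C(1+|k|)M^{2-n/6}\qquad\text{for all }k\in\Z^d .
\]
By \eqref{eq:H1}, also $\E\int_I\|\nabla Y\|_2^2\leq C$. Splitting the Fourier
series at $|k|=R\geq1$ gives
\[
\E\int_I\|Y\|_2^2\,dt\leq CR^{d+1}M^{2-n/6}+CR^{-2},
\]
and we take $R^{d+3}=M^{n/6-2}$.
\end{proof}

\subsection{Descent from infinity}

\begin{proof}[Proof of Proposition~\ref{prop:half}]
By Lemma~\ref{lem:Y}, there is a deterministic $s\in I$ with
$\E\|Y(s)\|_2^2\leq CM^{p-(n-12)/(3(d+3))}$. Jensen's inequality and the heat
kernel bound give
\[
\big\|e^{(T-s)\Delta}|U(s)|^2\big\|^{2n+1}
\leq\big\|e^{(T-s)\Delta}|Y(s)|^2\big\|\leq CM^{pd/2}\|Y(s)\|_2^2 .
\]
By \eqref{eq:omega}, the right side has expectation at most $CM^{-p-\omega}$.
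Together with \eqref{eq:mom}, this shows that
$\|e^{(T-s)\Delta}|U(s)|^2\|\leq\frac18$ and $\Gamma^*\leq\frac1{32}$ outside an
event of probability $CM^{-p-\omega}$. For large $M$, \eqref{eq:max} then gives
$(U^*)^2\leq\frac98$ and $\|U(T)\|^2\leq\frac14$. In particular $u=MU$ on $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $K$ be large, and choose $J\geq1$ with $\|u_0\|\leq2^JK$. Using the
independence of the increments of $W$, apply Proposition~\ref{prop:half}
successively with $M=2^JK,\dots,2K$. This takes a time at most $K^{-p}$ and brings
the norm down to $K$. Then apply it $\lceil K^p\rceil$ more times with $M=K$.
Adding the probabilities of failure, we obtain
\begin{equation}\label{eq:tailB}
\inf_{u_0}\PP\Big[\tau>1,\ \sup_{K^{-p}\leq t\leq1}\|u(t)\|\leq2K\Big]
\geq1-CK^{-\omega}.
\end{equation}
Letting $K\to\infty$ gives $\tau>1$ almost surely. The rest follows as in the proof
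of Theorem~\ref{thm:A}.
\end{proof}

\section{Convergence to equilibrium}\label{sec:mix}

In the setting of either theorem, \eqref{eq:tailA} or \eqref{eq:tailB} gives
\begin{equation}\label{eq:tight}
\lim_{R\to\infty}\ \sup_{u_0}\PP\Big[\sup_{1/2\leq t\leq1}\|u(t)\|>R\Big]=0 .
\end{equation}
It remains to couple solutions which start in a bounded set. We use a feedback
control and Girsanov's theorem, as in \cite{EMS,Hai}. To make the solutions meet in
finite time, we let the gain grow on dyadic intervals, in the manner of Lebeau and
Robbiano \cite{LR}.

\begin{lemma}\label{lem:small}
Suppose that \eqref{eq:main} is non-explosive and the noise is non-degenerate. For
each $R>0$ there are $t_*,\epsilon>0$ such that, whenever
$\|u_0\|,\|u_0'\|\leq R$, the measures $P_{t_*}(u_0,\cdot)$ and
$P_{t_*}(u_0',\cdot)$ dominate a common measure of mass $\epsilon$.
\end{lemma}

\begin{proof}
Let $u$ start from $u_0$, and put $R'=C_SR+2$. By \eqref{eq:S} and the continuity
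of $Z$, there is $t_*>0$, independent of $u_0$, such that the event
$\mathcal A=\{\sup_{t\leq t_*}\|u(t)\|<R'\}$ has probability at least $\frac12$.
Let $L$ be a Lipschitz constant for $f$ on the disc of radius $R'+4C_SR+1$.

For $j\geq0$ set $t_j=t_*(1-2^{-j})$ and $\lambda_j=4^j\lambda_0$. A large
$\lambda_0$ and a small $\varepsilon_0$ will be chosen below. Until the stopping
time $\varsigma=t_*\wedge\inf\{t:\|u(t)\|\geq R'\}$, let $w$ solve
\[
\partial_tw=(1+i\beta)\Delta w+f(u+w)-f(u)+g,\qquad w(0)=u_0'-u_0,
\]
where $g=-\lambda_je^{\varepsilon_0\Delta/\lambda_j}w$ on $[t_j,t_{j+1})$. Set $g=0$
after $\varsigma$.

Write $g=-\lambda_jw+\lambda_j(1-e^{\varepsilon_0\Delta/\lambda_j})w$. By
\eqref{eq:S}, the operator $(1-e^{s\Delta})S(t)$ has norm at most $C\sqrt{s/t}$ on
$\X$. As long as $\|w\|\leq4C_SR+1$, Duhamel's formula for $e^{-\lambda_jt}S(t)$
shows that $\Phi(t)=e^{\lambda_j(t-t_j)/2}\|w(t)\|$ satisfies
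\[
\Phi(t)\leq C_S\|w(t_j)\|+C\big(\sqrt{\varepsilon_0}+L/\lambda_j\big)
\sup_{[t_j,t]}\Phi,\qquad t\in[t_j,t_{j+1}].
\]
Choose $\varepsilon_0$ and $\lambda_0$ so that the last coefficient is at most
$\frac12$, and so that $2C_Se^{-\lambda_j(t_{j+1}-t_j)/2}\leq e^{-2^j}$ for all $j$.
By induction,
\[
\|w(t)\|\leq4C_SR\,e^{1-2^j}\qquad\text{for }t\in[t_j,t_{j+1}],\ t\leq\varsigma .
\]
In particular the assumed bound on $\|w\|$ is never violated. On $\mathcal A$ we
have $w(t)\to0$ as $t\uparrow t_*$.

Since $q_k\geq ce^{-|k|^{1/2}}$, we have
$\sup_kq_k^{-1}e^{-\varepsilon_0|k|^2/\lambda_j}\leq C\exp(C\lambda_j^{1/3})$. Hence
\[
\|g\|_\HH^2\leq C\sum_j\lambda_j^2\exp\big(C2^{2j/3}-2^{j+1}\big)\leq C,
\]
with a deterministic constant. By Girsanov's theorem,
$W'=W+\sigma^{-1}\int_0^\cdot g\,dt$ has the law of $W$ under a probability measure
$\mathcal E\,d\PP$, and $\E|\log\mathcal E|\leq C$. The solution started from $u_0'$
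and driven by $W'$ equals $u+w$ before $\varsigma$. On $\mathcal A$, it therefore
equals $u$ at time $t_*$. It follows that both transition measures dominate
\[
\E\big[(1\wedge\mathcal E)\,1_{\mathcal A}\,1_{\{u(t_*)\in\,\cdot\,\}}\big].
\]
The mass of this measure is bounded below, because $\PP[\mathcal A]\geq\frac12$ and
$\E|\log\mathcal E|\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We have
\[
u(1)=Z(1)+S(\tfrac12)\big(u(\tfrac12)-Z(\tfrac12)\big)
+\int_{1/2}^1S(1-s)f(u(s))\,ds .
\]
By \eqref{eq:S} and \eqref{eq:tight}, the last two terms are bounded in $C^1$ in
probability, uniformly in $u_0$. The law of $Z(1)$ does not depend on $u_0$. Hence
the family $\{P_t(u_0,\cdot):u_0\in\X,\ t\geq1\}$ is tight, and the
Krylov--Bogoliubov theorem gives an invariant measure $\mu$. By
Theorem~\ref{thm:A} or \ref{thm:B}, $P_1\Psi$ is bounded, so
$\int\Psi\,d\mu<\infty$.

Now let the noise be non-degenerate. Choose $R$ with
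$\PP[\|u(1)\|\leq R]\geq\frac12$ for all $u_0$. By Lemma~\ref{lem:small}, any two
of the measures $P_{1+t_*}(u_0,\cdot)$, $u_0\in\X$, have a common part of mass
$\epsilon/4$. Doeblin's argument gives
$\|\mu_1P_t-\mu_2P_t\|_{TV}\leq Ce^{-ct}\|\mu_1-\mu_2\|_{TV}$, and with it the
uniqueness of $\mu$. If $|\phi|\leq\Psi$ then $|P_1\phi|\leq C$, so the weighted
bound at time $t$ follows from the unweighted bound at time $t-1$.
\end{proof}

\section{Optimality}\label{sec:opt}

The next result shows that the stabilization needs both the noise and infinitely
many degrees of freedom. It also shows that two forced modes cannot be replaced by
one in Theorem~\ref{thm:B}.

\begin{proposition}\label{prop:opt}
Let $n\geq2$, $F(z)=az+(1+ib)|z|^2z$ and $a,b,\beta,\gamma\in\R$.
\begin{enumerate}[\rm(a)]
\item If $\sigma=0$, the solution starting from $\rho_0e^{ik\cdot x}$ explodes
whenever $\rho_0^2>\max(0,|k|^2-a)$.
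\item Let $\sigma>0$, and let $\mathcal K\subset\Z^d$ be finite and non-empty with
$q_k>0$ on $\mathcal K$. Then the Galerkin projection of \eqref{eq:main} onto the
modes in $\mathcal K$ explodes almost surely, from every initial condition.
\item If $\sigma>0$ and $q_k>0$ for exactly one $k$, then the solution of
\eqref{eq:main} starting from any multiple of $e^{ik\cdot x}$ explodes almost
surely.
\end{enumerate}
\end{proposition}

\begin{proof}
The drift preserves the line $\C e^{ik\cdot x}$, and on it the modulus solves
$\dot\rho=(a-|k|^2)\rho+\rho^3$. This proves (a), and reduces (c) to (b) with
$\mathcal K=\{k\}$.

For (b), let $Y$ be the spatial mean of $|u|^2$. The term $i\gamma|u|^{2n}u$ does
not contribute to $dY$. By Jensen's inequality the drift of $Y$ is at least
$2Y^2-CY$, and its quadratic variation has density at most $CY$. Hence
$\Theta=(1+Y)^{-1}$ has drift at most $-1$ on $\{\Theta\leq\Theta_0\}$, for some
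$\Theta_0\in(0,1)$. Start with $\Theta\leq\Theta_0/4$, and let $\varsigma$ be the
smaller of $\tau$ and the time at which $\Theta$ reaches $\Theta_0$. Optional
stopping gives $\E\varsigma\leq\frac14$ and $\PP[\varsigma<\tau]\leq\frac14$. Thus
$\PP[\tau\leq1]\geq\frac12$.

The set $\{\Theta>\Theta_0/4\}$ is a ball, and the diffusion is elliptic. It
therefore leaves this ball within unit time with probability bounded below. So
$\PP[\tau\leq2]\geq c>0$ from every initial condition, and the Markov property gives
$\tau<\infty$ almost surely.
\end{proof}

\begin{remark}
The range $p<2n+1$ in Theorem~\ref{thm:A} is sharp. The function
$F(z)=(|\gamma|+1)|z|^{2n+1}$ satisfies the bound in \eqref{eq:F} with $p=2n+1$.
For this $F$, the spatial mean $y$ of $\re u$ has drift at least $|y|^{2n+1}$, and
its martingale part is a non-zero multiple of a Brownian motion. By comparison and
Feller's test, the solution explodes almost surely.
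\end{remark}

\section{Conclusions}\label{sec:concl}

Theorems~\ref{thm:A} and \ref{thm:C} carry over to a PDE the main qualitative
conclusions of \cite{HM1,HM2}. The noise is additive and may be arbitrarily weak,
the lower-order terms are arbitrary, and the convergence to equilibrium is uniform
in the initial condition. The proof of Theorem~\ref{thm:A} uses two properties of the
leading-order equation: it dissipates a subcritical norm except on constant
states, and those states are linearly unstable. We expect the method to apply to
other systems with these properties.

Several questions are left open. We do not determine the true tail of $\mu$, as
\cite{HM2} does in the plane. Our exponent $\nu$ is presumably far from optimal, and
so is condition \eqref{eq:omega}, which for $d=1$ and cubic $F$ asks that
$n\geq103$. The defocusing case $\beta\gamma<0$ is not treated. When only finitely
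many modes are forced, we prove that an invariant measure exists but not that it is
unique. Finally, our arguments need the growth to be slower than the instability at
large amplitude. They do not apply to the purely cubic equation considered in
\cite{HS,PSKK}, in which the two have the same scaling.

\end{document}
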